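\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\Hn{\mathbb{H}^n}
\def\O{\Omega}
\def\e{\varepsilon}
\def\vp{\varphi}
\def\ol{\overline}
\def\mc{\mathcal}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\adj}{adj}
\def\dep{\operatorname{det}_+}

\title{\bf The Aleksandrov Maximum Principle on the Heisenberg group and its sharp exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find all the exponents $p$ for which the Aleksandrov maximum principle holds in $L^p$ for nondivergence operators built on the horizontal vector fields of the Heisenberg group $\Hn$. The coefficients are measurable and may degenerate. The estimate holds if and only if $p\geq Q+1$, where $Q=2n+2$ is the homogeneous dimension. The expected estimate in $L^Q$ is false, even for uniformly elliptic coefficients. We deduce a criterion for the positivity of the generalized principal eigenvalue, again with the optimal exponent.
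\end{abstract}

\section{Introduction}

The subject of this paper is the quantitative form of the Maximum Principle, in which the maximum of a subsolution is bounded by an integral norm of the right-hand side. We study it for the basic model of degenerate ellipticity, the Heisenberg group. Our aim is to decide which norms can be used.

The group $\Hn$ is $\R^{2n}\times\R$, with points $x=(z,t)$ and product
$$(z,t)(z',t')=\big(z+z',\,t+t'+\tfrac12 z\cdot Jz'\big),$$
where $J$ is block diagonal with blocks $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. The dilations $\delta_r(z,t)=(rz,r^2t)$ multiply volumes by $r^Q$, with $Q=2n+2$. The left invariant vector fields
$$X_k=\partial_{z_k}+\tfrac12\sum_jz_jJ_{jk}\,\partial_t,\qquad T=\partial_t$$
satisfy $[X_j,X_k]=J_{jk}T$. We write $\nabla u=(X_ku)_k$ and $\nabla^2u=\big(\frac12(X_jX_k+X_kX_j)u\big)_{jk}$. The space $S^{2,p}$ consists of the functions with $u,X_ku,X_jX_ku\in L^p$. We consider the operators
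$$F[u]=-\Tr(A(x)\nabla^2u),\qquad\text{and we set}\quad\mc D=(\det A)^{1/2n},$$
where the symmetric matrix $A$ is measurable and positive definite almost everywhere. As operators on $\R^{2n+1}$, they are degenerate at every point.

\begin{definition}
Let $1\leq p<\infty$. The \emph{Aleksandrov estimate holds in $L^p$} if for every bounded open set $\O$ there is a constant $C$, independent of $A$, such that
\begin{equation}\label{ABP}
\sup_\O u\leq\sup_{\partial\O}u+C\,\big\|(F[u])^+/\mc D\big\|_{L^p(\O)}
\qquad\text{for all }u\in S^{2,p}_{loc}(\O)\cap C(\ol\O).
\end{equation}
\end{definition}

We first review what is known. In $\R^N$ the corresponding estimate holds with $p=N$ \cite{Al}. It underlies the Krylov--Safonov theory, and the work of Berestycki, Nirenberg and Varadhan \cite{BNV} on the principal eigenvalue. The optimal exponents for a given ellipticity ratio were obtained recently \cite{CTW,HW}. For degenerate operators, Berestycki, Capuzzo Dolcetta, Porretta and Rossi \cite{BCPR} proved that the Maximum Principle is equivalent to the positivity of a generalized principal eigenvalue $\mu_1$. Their theorem is qualitative. An inequality such as \eqref{ABP} is what allows one to read the sign of $\mu_1$ from integral norms of the coefficients.

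On $\Hn$, Danielli, Garofalo and Nhieu \cite{DGN2} showed by a radial example that \eqref{ABP} fails for $p<Q$. Since then $Q$ has been the expected exponent, see \cite{DGN1,DGN2}. Maximum principles for horizontally convex functions were proved by Guti\'errez and Montanari \cite{GM} and by Garofalo and Tournier \cite{GaT}. In $\mathbb H^1$ they involve $\det\nabla^2u+\frac34(Tu)^2$, and the equation gives no pointwise control of $Tu$. Balogh, Calogero and Krist\'aly \cite{BCK} obtained estimates in terms of the horizontal normal mapping. For operators, barrier methods work when $A$ is close to the identity \cite{GuT}, or continuous and symplectic \cite{AGT}; the introduction of \cite{AGT} discusses the missing maximum principle. An Aleksandrov estimate for a different hypoelliptic class, the kinetic equations, has just been proved in \cite{kin}.

The classical proof rests on the fact that the integral of $\det D^2u$ is the volume of a gradient image. This has no direct analogue on $\Hn$. Our replacement for the determinant is the following function. For a Hermitian matrix $M$ we put $\dep M=\det M$ if $M\geq0$, and $\dep M=0$ otherwise. The function $\dep$ is continuous and nondecreasing.

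\begin{definition}
For a real symmetric $2n\times2n$ matrix $h$, let
$$V(h)=\int_0^\infty s^2\,\dep(h+isJ)\,ds .$$
\end{definition}

The function $V$ is continuous, nondecreasing and positively homogeneous of degree $2n+3=Q+1$. It vanishes unless $h>0$. Similar integrals, without the weight $s^2$, occur in the Morse inequalities of CR geometry \cite{HM}.

\subsection{Hypotheses and main results}

In the whole paper $n\geq1$, and $\O\subset\Hn$ is a bounded open set with no regularity assumption. We denote by $d$ the Euclidean diameter of the projection of $\O$ on $\R^{2n}$, and by $B$ the Euclidean unit ball of $\R^{2n+1}$.

\begin{theorem}\label{main}
The Aleksandrov estimate holds in $L^p$ if and only if $p\geq Q+1$. Moreover, there is $C_n$, depending only on $n$, such that every $u\in S^{2,Q+1}_{loc}(\O)\cap C(\ol\O)$ satisfies
\begin{equation}\label{mainest}
\sup_\O u-\sup_{\partial\O}u\leq C_n\,d^{\frac{Q+2}{Q+1}}\Big(\int_\O V(-\nabla^2u)\Big)^{\frac1{Q+1}}
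\leq C_n\,d^{\frac{Q+2}{Q+1}}\,\Big\|\frac{(F[u])^+}{\mc D}\Big\|_{L^{Q+1}(\O)} .
\end{equation}
\end{theorem}

One could hope to recover the exponent $Q$ for uniformly elliptic $A$, with a constant depending on the ellipticity. This is not possible: the Maximum Principle itself fails.

\begin{theorem}\label{unif}
Let $1\leq p<Q+\frac45$. There are $\Lambda<\infty$, a measurable $A$ with $I\leq A\leq\Lambda I$, and $u\in S^{2,p}(B)\cap C(\ol B)$ such that
$$F[u]\leq0\ \text{ a.e.\ in }B,\qquad u=0\ \text{ on }\partial B,\qquad u(0)>0 .$$
\end{theorem}

A few comments are needed. The function in Theorem \ref{unif} is a limit of smooth functions, uniformly and in $S^{2,p}$. Hence \eqref{ABP} fails for that operator, with any constant, also in the class of smooth functions. The obstruction is not a point singularity. It comes from oscillations in the vertical direction, repeated at infinitely many scales.

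The first inequality in \eqref{mainest} follows from a sharp one: for every smooth periodic function $\phi$ on $\Hn$, the mean value of $V(I+\nabla^2\phi)$ is at least $V(I)$. We prove this with a monotonicity formula along a degenerate parabolic flow. The consequences for viscosity subsolutions and for $\mu_1$ are given in Section \ref{sec:mu}.

If one restricts \eqref{ABP} to uniformly elliptic $A$ and lets $C$ depend on $A$, the two theorems place the critical exponent between $Q+\frac45$ and $Q+1$. We do not know its exact value.

\subsection{Examples}

\noindent{\em Coefficients bounded from below}

If $A\geq I$, then $\mc D\geq1$, and \eqref{mainest} bounds $u$ by $\|F[u]\|_{L^{Q+1}}$. Neither the exponent nor the constant depends on an upper bound for $A$. In particular, the Dirichlet problem has at most one solution in $S^{2,Q+1}_{loc}(\O)\cap C(\ol\O)$.

\medskip\noindent{\em Degenerating coefficients}

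On $\mathbb H^1$, the estimate holds in $L^5$ for $-aX_1^2-a^{-1}X_2^2$, with the same constant for all measurable $a>0$.

\medskip\noindent{\em The horizontal Monge--Amp\`ere operator}

For $n=1$ one has $V(h)=\frac2{15}(\dep h)^{5/2}$. So every $u\in C^2(\O)\cap C(\ol\O)$ with $\nabla^2u\geq0$ and $u=0$ on $\partial\O$ satisfies
$$\big(\sup_\O(-u)\big)^5\leq C\,d^{\,6}\int_\O(\det\nabla^2u)^{5/2}.$$
No vertical derivative appears.

\medskip\noindent{\em Pucci and Isaacs operators}

Lemma \ref{visc} gives the estimate for upper semicontinuous viscosity subsolutions, with continuous right-hand side, of any inf-sup of operators $-\Tr(A\nabla^2u)$ with $\det A\geq1$.

\section{Exploring the exponents below $Q+1$}\label{sec:ce}

In this section we prove Theorem \ref{unif} and the necessity part of Theorem \ref{main}.

\begin{proposition}\label{ce}
Let $O$ be a bounded open set, $u_0\in C^\infty(\Hn)$ and $\eta>0$.
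\begin{itemize}
\item[{\rm(i)}] If $1\leq p<Q+1$, there is $u$ with $u-u_0\in C_c^\infty(O)$, $|u-u_0|\leq\eta$ and
$$\int_O\dep(-\nabla^2u)^{p/2n}\leq\eta .$$
\item[{\rm(ii)}] If $1\leq p<Q+\frac45$, there are $u\in S^{2,p}(O)\cap C(\ol O)$ and a bounded measurable $A\geq I$ such that $u=u_0$ on $\partial O$, $|u-u_0|\leq\eta$ and $F[u]\leq0$ a.e.\ in $O$.
\end{itemize}
\end{proposition}

Take $O=B$ and $u_0=1-|x|^2$. Then (ii) is Theorem \ref{unif}. To use (i), note that the infimum of $\Tr(Ah)$ over $A>0$ with $\det A=1$ is $2n(\det h)^{1/2n}$ if $h\geq0$, and is $-\infty$ otherwise. Thus, with $f=2n\dep(-\nabla^2u)^{1/2n}+\eta$, the inequality $F[u]<f$ holds near each point of $\ol B$ for a suitable constant $A$. We glue these matrices by a partition of unity. The result has determinant at least $1$, by the concavity of $\det^{1/2n}$. After normalization we get a smooth $A$ with
\begin{equation}\label{chooseA}
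\det A=1,\qquad F[u]\leq f .
\end{equation}
As $\eta\to0$ we have $\|f\|_{L^p(B)}\to0$ and $u(0)\to1$. So \eqref{ABP} fails for $p<Q+1$.

The proof of Proposition \ref{ce} superposes oscillations on finer and finer scales, as in the laminate constructions of \cite{CFM}; see \cite{LST} for a recent counterexample for nondivergence equations in $\R^3$. Our basic oscillation is not a plane wave. It is the Gaussian mode that determines the constant in the $L^2$ Hessian estimate of Domokos and Manfredi \cite{DM}.

We denote by $h'$ the upper left $2\times2$ block of a matrix $h$, and we put $\nabla_0^2\vp=(\nabla^2\vp)'$. A matrix $S\in SL_2(\R)$, acting on $(z_1,z_2)$, defines a volume preserving automorphism of $\Hn$, and
\begin{equation}\label{SL}
\nabla_0^2(\vp\circ S)=S^t\big((\nabla_0^2\vp)\circ S\big)S,\qquad X_j^2(\vp\circ S)=(X_j^2\vp)\circ S\quad\text{for }j\geq3 .
\end{equation}
Let $\omega$ be an open ellipsoid and $\vp\in C^\infty_c(\omega)$. A \emph{copy} of $\vp$ is the function $y\,\delta_rx\mapsto r^2\vp(x)$, with domain $y\,\delta_r\omega$. Its second horizontal derivatives are distributed on that domain as those of $\vp$ on $\omega$. The copy and its horizontal gradient are small when $r$ is small. We will use the following fact.

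\begin{itemize}
\item[(C)] Suppose that a pair $(\omega,\vp)$ is attached to some neighbourhood of each point of a bounded open set. Then that set can be filled, up to an arbitrarily small measure, by the disjoint domains of finitely many arbitrarily small copies, each lying in a neighbourhood to which its pair is attached.
\end{itemize}
Indeed, up to a small measure the set is a finite union of disjoint open sets, each contained in one of the neighbourhoods, and Vitali's covering theorem applies in each of them.

We treat the two cases of the proposition together, with the following notation for symmetric $2\times2$ matrices $H$:
$$\begin{array}{llll}
\text{case (i):}& 2<q<5,&\nu(H)=(\dep H)^{1/2},&\mathsf G=SL_2(\R);\\[2pt]
\text{case (ii):}& q=24/5,&\nu(H)=\lambda_{\max}(H)^+,&\mathsf G=\{I\}.
\end{array}$$
In both cases $\nu$ is continuous, nondecreasing, $1$-homogeneous and invariant under $H\mapsto S^tHS$ for $S\in\mathsf G$. Also $\nu\geq\lambda_{\min}$, and if $\nu(H)<r$ then $H<rS^tS$ for some $S\in\mathsf G$.

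\begin{lemma}\label{Psi}
There are $\theta>0$ and a continuous $q$-homogeneous function $\Psi\geq0$ with the following properties. For every $H>0$ one has $\Psi(H)\geq\nu(H)^q$, and there are an ellipsoid $\omega$ and $\vp\in C_c^\infty(\omega)$ such that
\begin{equation}\label{decrease}
\frac1{|\omega|}\int_\omega\Psi(H+\nabla_0^2\vp)<(1-\theta)\Psi(H),\qquad\max\nu(H+\nabla_0^2\vp)<2\nu(H).
\end{equation}
\end{lemma}

\begin{proof}
Let $\zeta=z_1+iz_2$ and $E=e^{-|\zeta|^2/4+it}$. Then $X_1E=-\frac12\zeta E$ and $X_2E=\frac i2\zeta E$, whence
$$\nabla_0^2E=\frac E4\begin{pmatrix}\zeta^2-2&-i\zeta^2\\-i\zeta^2&-\zeta^2-2\end{pmatrix}.$$
For the weight $e^{-|\zeta|^2/2}$, the mean values of $\zeta^2$ and $|\zeta|^4$ are $0$ and $8$. Multiply $\operatorname{Re}E$ by a cut-off $\chi(\zeta/L,t/L^2)$, by a fixed test function of $z_3,\dots,z_{2n}$ and by a normalizing constant, and take $L$ large. We obtain test functions $\vp$ such that, for $G=\nabla_0^2\vp$, the integrals
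$$\int G_{11}^2,\qquad\int G_{22}^2,\qquad\int G_{11}G_{22},\qquad\int G_{12}^2$$
are arbitrarily close to $3,\,3,\,-1,\,2$. By \eqref{SL} with $S$ diagonal, the first two numbers can be changed to $3k$ and $3/k$, for any $k>0$. In addition, $\int G=0$.

Let $\Psi$ be a function of the eigenvalues $\lambda_1\geq\lambda_2$, smooth near $H\geq0$, and suppose $\nu(H)>0$. After a rotation $H$ is diagonal. The second differential of $\Psi$ at $H$ is then
$$\Psi_{11}G_{11}^2+2\Psi_{12}G_{11}G_{22}+\Psi_{22}G_{22}^2+2\,\frac{\Psi_1-\Psi_2}{\lambda_1-\lambda_2}\,G_{12}^2,$$
where the subscripts of $\Psi$ denote derivatives in $\lambda_1,\lambda_2$ and the quotient is extended by continuity. By Taylor's formula, a small multiple of $\vp$ satisfies \eqref{decrease} with some $\theta=\theta(H)>0$, provided that
\begin{equation}\label{second}
3k\Psi_{11}+\frac3k\Psi_{22}-2\Psi_{12}+4\,\frac{\Psi_1-\Psi_2}{\lambda_1-\lambda_2}<0\quad\text{for some }k>0 .
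\end{equation}

(i) Take $\Psi=\nu^q$. For $H=I$ and $k=1$ the left side of \eqref{second} is $q(q-5)<0$. Every $H>0$ has the form $rS^tS$, so by \eqref{SL} the same $\theta$ works for all $H>0$.

(ii) For $\frac12\leq\beta\leq\frac q2$ and $\alpha=q-\beta$, let
$$\Delta(\beta,l)=3l\,\alpha(\alpha-1)+3l^{-1}\beta(\beta-1)-2\beta(\alpha+2).$$
We claim that $\Delta(\beta,l)<0$ for some $l>0$. If $\beta\leq1$, take $l$ small. If $\beta>1$, the claim amounts to the positivity of $\beta(\alpha+2)^2-9\alpha(\alpha-1)(\beta-1)$. For $\beta=2-\xi$ this polynomial equals
$$\tfrac{18}{25}+\tfrac3{25}\xi+\tfrac{124}5\xi^2+8\xi^3,$$
which is positive for $\xi\geq-\frac25$. This proves the claim. By compactness, there is a finite set of values of $l$ over which $\min_l\Delta(\beta,l)$ is negative, uniformly in $\beta$.

We now take $\Psi=\lambda_1^q\,g(y)$, with $y=\lambda_2/\lambda_1$, $g(1)=1$ and $yg'/g=\beta(y)$. Here $\beta$ is smooth, equals $q/2$ for $y\geq\e$, equals $\frac12$ for $y\leq y_1$, and satisfies $0\leq y\beta'\leq\e$. Such a function exists if $y_1=y_1(\e)>0$ is small. For $y\geq\e$ we have $\Psi=\det^{q/2}$, so $\Psi$ is smooth where $\lambda_1=\lambda_2$. With $k=l/y$, the left side of \eqref{second} equals $\Psi/(\lambda_1\lambda_2)$ times
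$$\Delta(\beta,l)+y\beta'\,(3l+3l^{-1}+2)+4(\alpha-\beta)\frac y{1-y}.$$
The last two terms are $O(\e)$. We fix $\e$ so small that \eqref{second} holds for $0<y\leq1$.

On $(0,y_1]$ the function $g$ is a multiple of $\sqrt y$. We modify it for $y<y_1/2$ so that it is smooth and nonnegative, vanishes for $y\leq-1$, and satisfies $g>0$ and $g''<0$ on $[0,y_1]$. We set $\Psi=0$ if $\lambda_1\leq0$. For $0\leq y\leq y_1$ we have $\Psi_{22}<0$, so \eqref{second} holds with $k$ small. Thus \eqref{decrease} holds at each point of the compact set $\{H\geq0,\ \lambda_1=1\}$. Since it is an open condition on $H$, one $\theta$ works for all of them, and then for all $H>0$ by homogeneity. Finally, we multiply $\Psi$ by a constant to get $\Psi\geq\nu^q$ on this cone.
\end{proof}

\begin{lemma}\label{block}
There is $C$ such that for every $R\geq3$ one can find $K\geq1$ and $\vp\in C_c^\infty(B)$ with
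\begin{equation}\label{size}
\nu(I+\nabla_0^2\vp)<12R,\qquad K+X_j^2\vp<12RK\quad\text{for }j\geq3,
\end{equation}
and such that in $B$, outside a set of measure at most $CR^{-(q+2n-2)}$,
\begin{equation}\label{good}
\lambda_{\min}(\nabla_0^2\vp)<-2\qquad\text{or}\qquad X_j^2\vp<-2K\ \text{ for some }j\geq3 .
\end{equation}
\end{lemma}

\begin{proof}
Consider the functions $\vp_1\in C_c^\infty(B)$ for which $H=I+\nabla_0^2\vp_1$ satisfies $\nu(H)<2R$. Given one of them, let $W=\{x\in B:H>0,\ \frac12<\nu(H)<R\}$. Lemma \ref{Psi} attaches a pair $(\omega,\vp)$ to each point of $W$. By continuity, adding to $\vp_1$ a copy of $\vp$ placed near that point preserves the constraint. It also lowers the integral of $\Psi(H)$ over the domain of the copy by at least the fraction $\theta$. By (C), we can therefore lower $\int_B\Psi(H)$ by $2^{-q-1}\theta|W|$.

Choosing $\vp_1$ close to minimizing this integral, we obtain $|W|\leq R^{-q}$ and $\int_B\Psi(H)\leq\Psi(I)|B|$. Hence the set $Z=\{H>0,\ \nu(H)>\frac12\}\cap B$ has measure at most $CR^{-q}$. In $B\setminus Z$ we have $\lambda_{\min}(\nabla_0^2\vp_1)\leq-\frac12$.

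If $n=1$, take $\vp=6\vp_1$. Otherwise let $K=1+6\max_j\sup|X_j^2\vp_1|$. Choose a smooth $1$-periodic function $b$ with $-1\leq b''\leq R$, and with $b''=-1$ outside an interval of length $2/R$ in each period. Choose $\chi\in C_c^\infty(B)$ with $0\leq\chi\leq1$ and $|B\cap\{\chi<1\}|\leq R^{-(q+2n-2)}$. The function
$$\vp=6\vp_1+4K\chi\,L^{-2}\sum_{j\geq3}b(Lz_j)$$
satisfies
$$\nabla^2\vp=6\nabla^2\vp_1+4K\chi\operatorname{diag}\big(0,0,b''(Lz_3),\dots,b''(Lz_{2n})\big)+O(1/L).$$
For large $L$ we get $I+\nabla_0^2\vp\leq6H$, and \eqref{size} follows. Moreover, \eqref{good} can fail only where $\chi<1$, or at the points of $Z$ where $b''(Lz_j)\neq-1$ for all $j\geq3$. As $L\to\infty$, the measure of the latter set tends to a limit not exceeding $(2/R)^{2n-2}|Z|$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{ce}]
Put $\ol q=q+2n-2$. In case (ii) we have $p<\ol q$, and in case (i) we choose $q$ so that this holds. Take $K$ and $\vp$ from Lemma \ref{block}, with $R$ to be fixed. We construct smooth functions $u_k$ and open sets $O=O_0\supset O_1\supset\cdots$ such that $h_k=-\nabla^2u_k$ satisfies
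\begin{equation}\label{induct}
\nu(h_k')<r_k,\qquad(h_k)_{jj}<Kr_k\ \text{ for }j\geq3\qquad\text{in }O_k,\quad\text{where }r_k=(12R)^kr_0 .
\end{equation}
For $k=0$ this holds if $r_0$ is large.

Assume \eqref{induct}. Each point of $O_k$ has a neighbourhood where $h_k'<r_kS^tS$ for a fixed $S\in\mathsf G$. We attach to it the pair $(S^{-1}B,\,r_k\,\vp\circ S)$, and we use (C) to fill all but a fraction $R^{-\ol q}$ of $O_k$. Let $\vp_k$ be the sum of the copies, chosen so small that $|\vp_k|+|\nabla\vp_k|\leq2^{-k-1}\eta$. Set $u_{k+1}=u_k-\vp_k$. On the domain of a copy,
$$h_{k+1}'\leq r_kS^t(I+\nabla_0^2\vp)S,\qquad(h_{k+1})_{jj}\leq r_k(K+X_j^2\vp)\quad\text{for }j\geq3,$$
with the derivatives of $\vp$ taken at the corresponding point of $B$. By \eqref{size}, the bounds \eqref{induct} for $k+1$ hold in all of $O_k$. Where \eqref{good} holds, $h_{k+1}$ has a negative eigenvalue, which in case (ii) is less than $-r_k$. We obtain $O_{k+1}$ by removing from $O_k$ a large compact set of such points. Then $|O_{k+1}|\leq C'R^{-\ol q}|O_k|$, with $C'$ independent of $R$. We fix $R$ so that $C'R^{-\ol q}(12R)^p<1$. With this choice $r_k^p|O_k|\to0$ geometrically.

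(i) We have $\dep h_k=0$ in $O\setminus O_k$. In $O_k$, the Hadamard--Fischer inequality and \eqref{induct} give $\dep h_k\leq K^{2n-2}r_k^{2n}$. So we can take $u=u_k$ with $k$ large.

(ii) Here $S=I$, so all the second horizontal derivatives of $\vp_k$ are bounded by a fixed multiple of $r_k$. They vanish outside $O_k$. Hence $u_k$ converges to some $u$, uniformly and in $S^{2,p}(O)$. Almost everywhere in $O_k\setminus O_{k+1}$, the matrix $h=-\nabla^2u$ equals $h_{k+1}$. It has an eigenvalue below $-r_k$, and operator norm at most $K'r_k$, with $K'$ independent of $k$. Let $e(x)$ be a measurable unit eigenvector for its least eigenvalue, and let $A=I+2nK'e\otimes e$. Then $F[u]=\Tr(Ah)\leq0$ a.e.\ in $O$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:proof}

It remains to prove \eqref{mainest}. The estimate for $p>Q+1$ then follows from H\"older's inequality.

For $h\geq0$ let
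$$\kappa(h)=\max\{s\geq0:h+isJ\geq0\}.$$
The pairs $(h,s)$ with $h+isJ\geq0$ form a closed convex cone. So $\kappa$ is concave, upper semicontinuous, nondecreasing and $1$-homogeneous. It vanishes if $h$ is singular. If $h>0$, write the eigenvalues of the antisymmetric matrix $h^{-1/2}Jh^{-1/2}$ as $\pm i/\kappa_j$, with $\kappa_j>0$. Since $\det J=1$,
\begin{equation}\label{sympl}
\det(h+isJ)=\prod_{j=1}^n(\kappa_j^2-s^2),\qquad\kappa(h)=\min_j\kappa_j .
\end{equation}
It follows that
\begin{equation}\label{Vdet}
V(h)\leq(\dep h)^{\frac{Q+1}{2n}} .
\end{equation}
Together with $2n\,\mc D\,(\dep h)^{1/2n}\leq(\Tr Ah)^+$, this gives the second inequality in \eqref{mainest}.

Semiconcavity and semiconvexity are meant in the Euclidean sense. We recall that a locally semiconcave function is locally Lipschitz and twice differentiable almost everywhere. Its distributional Hessian is a measure, whose absolutely continuous part is the pointwise Hessian and whose singular part is nonpositive \cite[Chapter 6]{EG}.

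\subsection{Reduction to a periodic inequality}

A function $\phi$ is \emph{periodic} if $\phi(\gamma x)=\phi(x)$ for all $\gamma$ in the subgroup $\Z^{2n}\times\frac12\Z$. A fundamental domain is $Y=[0,1)^{2n}\times[0,\frac12)$. For smooth periodic $\phi$ one has $\int_YX_j\phi=\int_YT\phi=0$. We put $P(x)=|z|^2/2$, so that $\nabla^2P=I$.

\begin{proposition}\label{per}
There is $C_0=C_0(n)$ such that every periodic, locally semiconcave function $\phi$ satisfies
$$\int_{Y_\phi}V(I+\nabla^2\phi)\geq V(I)\,|Y|,\qquad\text{where }\ Y_\phi=\{x\in Y:\phi\leq\min\phi+C_0,\ |\nabla\phi|\leq C_0\}.$$
\end{proposition}

We first show that this implies the theorem.

\begin{proposition}\label{geom}
Let $u\in C(\ol\O)$ be locally semiconvex in $\O$, with $u\leq0$ on $\partial\O$ and $m=\max u>0$. Then
$$m\leq C_n\,d^{\frac{Q+2}{Q+1}}\Big(\int_\Gamma V(-\nabla^2u)\Big)^{\frac1{Q+1}},\qquad\text{where }\ \Gamma=\{x\in\O:u>0,\ |\nabla u|\leq m/d\}.$$
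\end{proposition}

\begin{proof}
By a left translation, a dilation and a multiplication of $u$, we may assume $d=1$ and $m=u(0)=1$. Then $|z|\leq1$ in $\O$. Let $L=C_0+2$ and $f=1-P-Lu$. Since $f\geq\frac12$ on $\partial\O$, the function $f_0=\min(f,0)$, extended by zero, is locally semiconcave and has compact support. So $\phi(x)=\min_\gamma f_0(\gamma x)$ is periodic and locally semiconcave, and $\min\phi\leq1-L$.

At a point $x\in Y_\phi$ we have $\phi(x)<0$. Hence $f(\gamma\,\cdot)$ touches $\phi$ from above at $x$, for some $\gamma$ with $\gamma x\in\O$. For almost every such $x$ this gives
$$u(\gamma x)>0,\qquad L|\nabla u(\gamma x)|\leq C_0+1,\qquad I+\nabla^2\phi(x)\leq-L\nabla^2u(\gamma x).$$
In particular $\gamma x\in\Gamma$. Summing over $\gamma$, we get $V(I)|Y|\leq L^{Q+1}\int_\Gamma V(-\nabla^2u)$ from Proposition \ref{per}.
\end{proof}

Now let $u\in S^{2,Q+1}_{loc}(\O)\cap C(\ol\O)$. Smooth averages of the left translates $u(gx)$ converge to $u$ uniformly and in $S^{2,Q+1}$ on any $\O'\subset\subset\O$. We subtract from each of them its maximum on $\partial\O'$, apply Proposition \ref{geom} and pass to the limit. Letting $\O'$ exhaust $\O$, we obtain the first inequality in \eqref{mainest}.

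The rest of the section is the proof of Proposition \ref{per}. The idea is to let $P+\phi$ evolve by
\begin{equation}\label{flow}
-v_\tau\,\kappa(\nabla^2v)=1,
\end{equation}
an equation which resembles Krylov's parabolic Monge--Amp\`ere equation \cite{Kr}. Formally, $\int_YV(\nabla^2v)$ does not increase along this flow. We do not need smooth solutions of \eqref{flow}, because the computation extends to subsolutions.

\subsection{A monotonicity formula}

For a smooth function $v$ we write
$$h=\nabla^2v,\qquad w=\tfrac12Tv,\qquad N_s=\det(h+isJ),\qquad\adj(h+isJ)=U_s+iW_s .$$
Here $\adj$ denotes the adjugate matrix. The number $N_s$ is real, $U_s$ is real symmetric, and $W_s$ is real antisymmetric with $W_0=0$. For a matrix field $Z$, let $\dv Z$ be the row vector with entries $\sum_kX_kZ_{kl}$. The next lemma explains the weight $s^2$ in the definition of $V$.

\begin{lemma}\label{divs}
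For every fixed $s\in\R$,
$$\dv(s^2U_s)=(\nabla w)^t\,\partial_s(s^2W_s),\qquad\dv W_s=-(\nabla w)^t\,\partial_sU_s,\qquad\partial_sN_s=\sum_{k,l}(W_s)_{kl}J_{kl}.$$
Moreover, $(\dv U_0)\nabla w=0$.
\end{lemma}

\begin{proof}
From $h_{ba}=X_bX_av-J_{ba}w$ we get
\begin{equation}\label{codazzi}
X_kh_{ba}-X_bh_{ka}=2J_{kb}X_aw-J_{ba}X_kw+J_{ka}X_bw .
\end{equation}
At a given point, $M=h+isJ$ is invertible for all but finitely many $s$. Take such an $s\neq0$, and let $R=M^{-1}$ and $Z=N_sR=U_s+iW_s$. Then
$$X_kZ=N_s\big(\Tr(R\,X_kh)R-R(X_kh)R\big).$$
Therefore $\dv Z=N_s\,c^tR$, where $c_k=\sum_{a,b}R_{ba}(X_kh_{ba}-X_bh_{ka})$. By \eqref{codazzi}, $c=\big(2JR+\Tr(RJ)I+JR^t\big)\nabla w$. Hence
$$\dv Z=(\nabla w)^t\,N_s\big(\Tr(RJ)R-RJR-2R^tJR\big).$$
Now $\partial_sZ=iN_s(\Tr(RJ)R-RJR)$. Also $R^t-R=R^t(M-M^t)R=2is\,R^tJR$, so that $N_sR^tJR=-W_s/s$. We conclude that
$$\dv Z=(\nabla w)^t\Big(-i\,\partial_sZ+\frac2sW_s\Big).$$
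The real and imaginary parts give the first two identities, which extend to all $s$ by continuity. Letting $s\to0$ we find $\dv U_0=3(\nabla w)^t\partial_sW_s|_{s=0}$, and the last assertion follows by antisymmetry. Finally, $\partial_sN_s=i\Tr(ZJ)=-\Tr(W_sJ)$.
\end{proof}

Let $\mc G(h,q)=\sqrt{-q\,\kappa(h)}$ for $h\geq0$ and $q\leq0$. This function is concave and $1$-homogeneous, hence superadditive. The set
$$\mc F=\{\mc G\geq1\}=\{(h,q):q<0,\ h+i\sigma J\geq0\text{ for }\sigma=-1/q\}$$
is closed and convex, and it is stable under increasing $h$. We call \emph{subsolution} a smooth function $v(x,\tau)$ with $(\nabla^2v,v_\tau)\in\mc F$.

\begin{lemma}\label{mono}
Let $v$ be a subsolution on $\Hn\times[a,b]$, with $v-P$ periodic in $x$. Set $\sigma=-1/v_\tau$ and
$$\mc E_v(\tau)=\int_Y\int_0^{\sigma(x,\tau)}s^2N_s\,ds\,dx .$$
Then
$$\mc E_v'(\tau)\leq\int_YN_\sigma\big(\sigma^4v_{\tau\tau}+\tfrac14v_{tt}\big)\,dx .$$
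\end{lemma}

\begin{proof}
Let $\mc U=\int_0^\sigma s^2U_s\,ds$ and $\mc W=\int_0^\sigma W_s\,ds$. By Lemma \ref{divs},
$$\dv\mc U=\sigma^2\big((\nabla\sigma)^tU_\sigma+(\nabla w)^tW_\sigma\big),\qquad
\dv\mc W=(\nabla\sigma)^tW_\sigma-(\nabla w)^t(U_\sigma-U_0).$$
We have $\partial_\tau N_s=\Tr(U_s\nabla^2v_\tau)$, $\sigma_\tau=\sigma^2v_{\tau\tau}$ and $\nabla v_\tau=\sigma^{-2}\nabla\sigma$. An integration by parts yields
\begin{equation}\label{id1}
\mc E_v'=\int_Y\Big(N_\sigma\sigma^4v_{\tau\tau}-(\nabla\sigma)^tU_\sigma\nabla\sigma-(\nabla w)^tW_\sigma\nabla\sigma\Big).
\end{equation}
Next, since $TN_0=2\Tr(U_0\nabla^2w)$ and $(\dv U_0)\nabla w=0$,
\begin{equation}\label{id0}
\tfrac12\int_YN_0\,Tw=-\int_Yw\Tr(U_0\nabla^2w)=\int_Y(\nabla w)^tU_0\nabla w .
\end{equation}
By the antisymmetry of $\mc W$ and the third identity of Lemma \ref{divs},
$$\sum_{k,l}\mc W_{kl}X_kX_lw=\tfrac12(N_\sigma-N_0)\,Tw .$$
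We expand $0=\int_Y\sum_{k,l}X_k(\mc W_{kl}X_lw)$. The terms with $N_0$ and $U_0$ cancel by \eqref{id0}, and we are left with
\begin{equation}\label{id2}
0=\int_Y\Big(\tfrac14N_\sigma v_{tt}-(\nabla w)^tU_\sigma\nabla w-(\nabla w)^tW_\sigma\nabla\sigma\Big).
\end{equation}
With $\xi=\nabla\sigma+i\nabla w$, the sum of \eqref{id1} and \eqref{id2} reads
$$\mc E_v'=\int_YN_\sigma\big(\sigma^4v_{\tau\tau}+\tfrac14v_{tt}\big)-\int_Y\ol\xi^{\,t}\adj(h+i\sigma J)\,\xi .$$
The matrix $h+i\sigma J$ is nonnegative, and hence so is its adjugate.
\end{proof}

\subsection{An envelope of subsolutions}

Let $\phi$ be as in Proposition \ref{per}, and let $u_0=P+\phi$. There is $K\geq1$ such that $|\phi|\leq K$ and
\begin{equation}\label{sc0}
\tfrac12\big(u_0(gx)+u_0(g^{-1}x)\big)\leq u_0(x)+K|g|^2(1+|z|^2)\qquad\text{for all }g,x\in\Hn,
\end{equation}
where $|g|$ is the Euclidean norm. To see this, write $g^{\pm1}x=xg_1^{\pm1}$, where $g_1=x^{-1}gx$ satisfies $|g_1|\leq|g|(1+|z|)$. The point $x$ is the Euclidean midpoint of $xg_1$ and $xg_1^{-1}$. So $\phi(xg_1)+\phi(xg_1^{-1})-2\phi(x)\leq C|g_1|^2$ for $x\in Y$, by semiconcavity if $|g_1|\leq1$ and by boundedness otherwise. By periodicity this holds for all $x$, and \eqref{sc0} follows.

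Fix $\e\in(0,1)$ and consider the obstacle
$$\psi(x,\tau)=u_0(x)-\e\log\tau\qquad\text{on }\Hn\times(0,\infty).$$
Let $\mc S$ be the set of subsolutions $v\leq\psi$ on $\Hn\times(0,\infty)$, and let $u=\sup_{v\in\mc S}v$. Since $P-\tau-K\in\mc S$,
\begin{equation}\label{bounds}
P-\tau-K\leq u\leq\psi .
\end{equation}
We obtain the regularity of $u$ from the symmetries of the problem, as Bedford and Taylor \cite{BT} did for plurisubharmonic envelopes.

\begin{lemma}\label{env}
The function $u$ has the following properties.
\begin{itemize}
\item[{\rm(a)}] $u-P$ is periodic in $x$, and $u+\e\log\tau$ is nonincreasing in $\tau$.
\item[{\rm(b)}] $u$ is locally semiconcave in $(x,\tau)$, and $\nabla^2u\leq C(1+|\log\tau|)I$ for $\tau\leq1$.
\item[{\rm(c)}] The distribution $\nabla^2u$ is a locally bounded function, and $(\nabla^2u,u_\tau)\in\mc F$ a.e.
\item[{\rm(d)}] With $\sigma=-1/u_\tau$, one has $\det(\nabla^2u+i\sigma J)=0$ a.e.\ in $\{u<\psi\}$.
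\item[{\rm(e)}] For a suitable $C_0(n)$, almost every $(x,\tau)$ with $x\in Y$ and $u(x,\tau)=\psi(x,\tau)$ satisfies $x\in Y_\phi$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) The function $P(\gamma x)-P(x)$ is affine in $z$. Hence, if $v\in\mc S$, the functions $v(\gamma x,\tau)-P(\gamma x)+P(x)$ and $v(x,\lambda\tau)+\e\log\lambda$, with $\lambda\geq1$, belong to $\mc S$.

(b) Let $g\in\Hn$ and $r\in\R$ be small, and put $\delta=2K|g|^2+r^2$. For $v_+,v_-\in\mc S$, consider
$$v(x,\tau)=\frac{1-2\delta}2\sum_\pm v_\pm\big(g^{\pm1}x,(1\pm r)\tau\big)+\delta\big(P(x)-9\tau-2K-1\big).$$
By the superadditivity of $\mc G$,
$$\mc G(\nabla^2v,v_\tau)\geq(1-2\delta)\frac{\sqrt{1+r}+\sqrt{1-r}}2+3\delta\geq(1-2\delta)(1-r^2)+3\delta\geq1 .$$
By \eqref{sc0}, $\frac12\sum_\pm\psi(g^{\pm1}x,(1\pm r)\tau)\leq\psi(x,\tau)+\delta(1+P)$. Using $\psi\geq P-\tau-K$, we get
$$v-\psi\leq\delta\big(-2\psi+2P-9\tau-2K\big)\leq0 .$$
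So $v\in\mc S$. Taking the supremum over $v_\pm$ gives
$$\frac12\sum_\pm u\big(g^{\pm1}x,(1\pm r)\tau\big)-u(x,\tau)\leq\delta\Big(9\tau+2K+1+\sum_\pm\psi\big(g^{\pm1}x,(1\pm r)\tau\big)\Big).$$
For $g=(\zeta,\rho)$, the two points on the left are $(x,\tau)\pm(\zeta,\,\rho+\frac12\zeta\cdot Jz,\,r\tau)$. Thus the Euclidean second difference quotients of the locally bounded function $u$ are locally bounded above. This is semiconcavity. The choice $r=0$, with $x\in Y$, gives the bound on $\nabla^2u$.

(c) For $\eta>0$ choose a smooth convex function $\vartheta$ with $\vartheta(s)=|s|$ for $|s|\geq\eta$, and let
$$m_\eta(a,b)=\tfrac12\big(a+b+\vartheta(a-b)\big)-\eta .$$
Then $\max(a,b)-\eta\leq m_\eta(a,b)\leq\max(a,b)$, with equality on the left if $|a-b|\geq\eta$. The function $m_\eta$ is convex, and its partial derivatives are nonnegative with sum $1$. So $m_\eta(v_1,v_2)$ is a subsolution whenever $v_1$ and $v_2$ are. Since $u$ is continuous, it follows that $u$ is a locally uniform limit of elements of $\mc S$.

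In particular $\nabla^2u\geq0$ as a distribution. On the other hand, $\nabla^2u$ is the Euclidean Hessian evaluated on the vectors $X_j(x)$. By (b) it is locally bounded above, so it is a locally bounded function. The inclusion in $\mc F$ passes to the weak limit, because $\mc F$ is closed and convex.

(d) Let $y_0=(x_0,\tau_0)$ be a point of twice differentiability, with $u(y_0)<\psi(y_0)$ and $(\nabla^2u,u_\tau)(y_0)\in\mc F$. Suppose that the determinant is not zero there. Then $(\nabla^2u,u_\tau)(y_0)$ is interior to $\mc F$. Let $\vp$ be the second order Taylor polynomial of $u$ at $y_0$, minus a small multiple of $|y-y_0|^2$. On a small closed ball $D$ centred at $y_0$, the function $\vp$ is a subsolution, $\vp<\psi$ in $D$, and $\vp<u$ on $\partial D$.

Choose $v\in\mc S$ and $\eta>0$ with $v>\vp+3\eta$ on $\partial D$ and $\vp+2\eta\leq\psi$ in $D$. The function equal to $m_\eta(v,\vp+2\eta)$ in $D$, and to $v-\eta$ elsewhere, belongs to $\mc S$. It exceeds $u$ at $y_0$, a contradiction.

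(e) Fix $\tau$ and let $f=u(\cdot,\tau)-P$. The elements of $\mc S$ are convex along the horizontal lines $s\mapsto x(se,0)$, $|e|=1$, and so is $u(\cdot,\tau)$. Thus $f(x(se,0))+s^2/2$ is convex in $s$. If $l$ is a one-sided derivative of this function at $0$, then $f(x(le,0))\geq f(x)+l^2/2$. Therefore $f$ is Lipschitz along horizontal lines, with constant $\sqrt{2\osc f}$.

Any two points of $Y$ are joined by a horizontal polygonal line of length at most $\ell=\ell(n)$. By periodicity, $\osc f\leq\ell\sqrt{2\osc f}$. Hence $\osc f\leq2\ell^2$ and $|\nabla f|\leq2\ell$. If $u(x,\tau)=\psi(x,\tau)$, then $\phi-f$ attains its minimum at $x$. So (e) holds with $C_0=2\ell^2+2\ell$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{per}]
By Lemma \ref{env}(c), the quantities $\sigma$, $N_s$ and $\mc E_u$ associated with $u$ are defined almost everywhere. Below, $u_{\tau\tau}$ and $u_{tt}$ denote pointwise derivatives. Their positive parts are locally bounded, and they dominate the corresponding distributional derivatives.

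\smallskip\emph{Step 1: for almost all $0<a<b$,}
\begin{equation}\label{weakmono}
\mc E_u(b)-\mc E_u(a)\leq\int_a^b\!\!\int_YN_\sigma\big(\sigma^4u_{\tau\tau}^++\tfrac14u_{tt}^+\big)\,dx\,d\tau .
\end{equation}
We work on a compact interval of positive times. Take a smooth compactly supported probability density $\chi(\zeta,\rho,r)$ on $\R^{2n}\times\R\times\R$, even in $\zeta$, and put
$$f^\delta(x,\tau)=\int f\big(x(\delta^2\zeta,\delta\rho),\,\tau+\delta r\big)\,\chi\,d\zeta\,d\rho\,dr .$$
This smoothing commutes with $T$ and $\partial_\tau$, preserves periodicity, and changes $P$ by a constant. Moreover, $f^\delta\to f$ in $L^1_{loc}$.

Applying $X_j$ to $f^\delta$ amounts to applying $X_j+\delta^2(J\zeta)_jT$ to $f$ under the integral. So $\nabla^2(u^\delta)-(\nabla^2u)^\delta$ consists of averages of terms $\delta^2\zeta_jTX_ku$ and $\delta^4\zeta_j\zeta_kT^2u$. We integrate by parts once in $\rho$, at the cost of a factor $1/\delta$. Since $u$ is locally Lipschitz and the difference is periodic, its norm is at most $C\delta$. Let $\theta=2C\delta$ and
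$$v_\delta=(1-\theta)u^\delta+\theta(P-2\tau).$$
Then $\nabla^2v_\delta\geq(1-\theta)(\nabla^2u)^\delta+\frac\theta2I$. The set $\mc F$ is convex and contains $(\frac12I,-2)$, so $v_\delta$ is a subsolution.

We apply Lemma \ref{mono} to $v_\delta$. Its factor $N_\sigma$ is nonnegative, and its derivatives $\partial_\tau^2v_\delta$ and $\partial_t^2v_\delta$ are bounded above by $(u_{\tau\tau}^+)^\delta$ and $(u_{tt}^+)^\delta$. These two functions, as well as $\nabla^2v_\delta$ and $-1/\partial_\tau v_\delta\leq\kappa(\nabla^2v_\delta)$, are uniformly bounded. They converge almost everywhere along a sequence $\delta\to0$. Dominated convergence and Fubini's theorem give \eqref{weakmono}.

\smallskip\emph{Step 2: upper bound.}
By Lemma \ref{env}(a), $\sigma\leq\tau/\e$. By \eqref{sympl} and Lemma \ref{env}(b), for almost every $a\leq1$,
$$\mc E_u(a)\leq C(a/\e)^3(1+|\log a|)^{2n},$$
which tends to $0$ with $a$. By Lemma \ref{env}(d), only the contact set $\{u=\psi\}$ contributes to \eqref{weakmono}. The function $\psi-u$ has a minimum at each contact point. So, at almost all of them,
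$$x\in Y_\phi,\qquad\sigma=\tau/\e,\qquad u_{\tau\tau}\leq\e/\tau^2,\qquad u_{tt}\leq\phi_{tt}\leq4K_1,\qquad N_\sigma\leq\dep(\nabla^2u_0+i\sigma J),$$
where $K_1>0$ depends only on $\phi$. With the substitution $\tau=\e s$ we obtain, for almost every $b>0$,
\begin{equation}\label{upper}
\mc E_u(b)\leq I_\e:=\int_{Y_\phi}\int_0^\infty(s^2+K_1\e)\,\dep(\nabla^2u_0+isJ)\,ds\,dx .
\end{equation}

\smallskip\emph{Step 3: lower bound.}
Since $\kappa(\nabla^2u)\geq\sigma$, formula \eqref{sympl} gives $N_s\geq(\sigma^2-s^2)^n$ for $0\leq s\leq\sigma$. Hence $\mc E_u\geq V(I)\int_Y\sigma^{Q+1}$. By \eqref{bounds}, the mean value of $1/\sigma=-u_\tau$ on $Y\times(1,b)$ is at most $(b+2K)/(b-1)$. Jensen's inequality and \eqref{upper} then give
$$I_\e\geq\frac1{b-1}\int_1^b\mc E_u\,d\tau\geq V(I)\,|Y|\Big(\frac{b-1}{b+2K}\Big)^{Q+1}.$$
We let $b\to\infty$ and then $\e\to0$. Since $\nabla^2u_0$ is bounded above, $I_\e$ tends to $\int_{Y_\phi}V(\nabla^2u_0)$.
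\end{proof}

This completes the proof of Theorem \ref{main}.

\section{Conditions for the positivity of $\mu_1$}\label{sec:mu}

We now return to the setting of \cite{BCPR}. Consider
$$L[u]=-\Tr(A(x)\nabla^2u)-b(x)\cdot\nabla u-c(x)u,$$
where $A>0$ and $b$ are Lipschitz, and $c$ is continuous, in a neighbourhood of $\ol\O$. A function $u\in USC(\ol\O)$ is a viscosity subsolution of the Dirichlet problem if $L[\vp](x)\leq0$ whenever a $C^2$ function $\vp$ touches $u$ from above at $x\in\ol\O$, and either $x\in\O$ or $u(x)>0$. The number $\mu_1(L,\O)$ is the supremum of the $\lambda$ for which $L[\phi]=\lambda\phi$ has a positive lower semicontinuous viscosity supersolution in some neighbourhood of $\ol\O$.

In Euclidean coordinates, the matrix of second order coefficients of $L$ has the form $\Sigma^t\Sigma$ with $\Sigma$ Lipschitz. Hence Theorem 1.3 of \cite{BCPR} applies: \emph{all subsolutions of the Dirichlet problem are nonpositive if and only if $\mu_1(L,\O)>0$.}

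\begin{theorem}\label{mu}
One has $\mu_1(L,\O)>0$ whenever
\begin{equation}\label{small}
C_n\,d^{\frac{Q+2}{Q+1}}\,\Big\|\frac{d^{-1}|b|+c^+}{\mc D}\Big\|_{L^{Q+1}(\ol\O)}<1 .
\end{equation}
The exponent cannot be lowered. There is a bounded domain $\O$ such that, for every $1\leq p<Q+1$, one can have $\mu_1(L,\O)\leq0$ with $A$ smooth, $\det A=1$, $b=0$ and $\|c\|_{L^p(\ol\O)}$ arbitrarily small.
\end{theorem}

The first part rests on a viscosity version of Proposition \ref{geom}, which involves no particular operator.

\begin{lemma}\label{visc}
Let $u\in USC(\ol\O)$ with $m=\max u>0$, and let $f\in C(\ol\O)$. Assume that $\dep(-\nabla^2\vp(y))^{1/2n}\leq f(y)$ whenever a $C^2$ function $\vp$ touches $u$ from above at a point $y\in\ol\O$ where $u(y)>0$ and $|\nabla\vp(y)|\leq m/d$. Then
$$m\leq C_n\,d^{\frac{Q+2}{Q+1}}\,\|f\|_{L^{Q+1}(\ol\O)} .$$
\end{lemma}

\begin{proof}
The function
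$$u^\eta(x)=\max_{y\in\ol\O}\big(u(y)-\eta^{-1}|yx^{-1}|^2\big)$$
is locally semiconvex in $\Hn$ and has maximum $m$. It is nonpositive outside the Euclidean $C\sqrt\eta$-neighbourhood $\O_\eta$ of $\ol\O$. The horizontal diameter $d_\eta$ of $\O_\eta$ decreases to $d$ as $\eta\to0$.

Let $x$ be a point of twice differentiability with $u^\eta(x)>0$ and $|\nabla u^\eta(x)|\leq m/d_\eta$. Let $y$ realize the maximum, and put $g=yx^{-1}$. Then $u(y)>0$, $|y-x|\leq C\sqrt\eta$, and $u^\eta(g^{-1}\cdot)+\eta^{-1}|g|^2$ touches $u$ from above at $y$. We replace $u^\eta$ by its Taylor polynomial at $x$ plus an arbitrarily small multiple of $|\cdot-x|^2$. By the left invariance of the $X_j$, the hypothesis gives $\d\relax$%
\unskip$\dep(-\nabla^2u^\eta(x))^{1/2n}\leq f(y)$.

Extend $f$ continuously to $\Hn$. We apply Proposition \ref{geom} and \eqref{Vdet} to $u^\eta$ in $\O_\eta$, and let $\eta\to0$.
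\end{proof}

\begin{proof}[Proof of Theorem \ref{mu}]
Suppose that a subsolution of the Dirichlet problem has maximum $m>0$. Then Lemma \ref{visc} applies with $f=m(d^{-1}|b|+c^+)/\mc D$, and its conclusion contradicts \eqref{small}. Hence $\mu_1(L,\O)>0$.

For the second part, let $\rho=1-(|z|^2-2)^2-t^2$ and $\O=\{\rho>0\}$. We have
$$|\nabla\rho|^2=|z|^2\big(16(|z|^2-2)^2+t^2\big)>0\qquad\text{on }\{0\leq\rho\leq\tfrac12\}.$$
So, for large $k$, the horizontal Hessian of $u_0=e^{k\rho}-1$ has a positive eigenvalue on this set, and $u_0\geq2$ in $O=\{\rho>\frac12\}$. Let $u$ be given by Proposition \ref{ce}(i), with $\eta<1$. Then $u\geq1$ in $O$, and $Z=\{x\in\ol\O:\nabla^2u\leq0\}$ is a compact subset of $O$.

Take $\chi\in C_c^\infty(O)$ with $0\leq\chi\leq1$ and $\chi=1$ on $Z$. On $\ol\O$ let $f=2n\dep(-\nabla^2u)^{1/2n}+\eta\chi$, which has compact support in $O$. As in \eqref{chooseA}, there is a smooth $A$ with $\det A=1$ and $F[u]\leq f$ on $\ol\O$. Put $c=f/u$ in $O$ and $c=0$ elsewhere. Then $L[u]\leq0$ in $\O$ and $u=0$ on $\partial\O$, while $u$ is positive in $O$. Therefore $\mu_1(L,\O)\leq0$. Finally, $\|c\|_{L^p}\leq\|f\|_{L^p}\to0$ as $\eta\to0$.
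\end{proof}

\end{document}
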